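# Time reversal along rays and the stationary inverse source problem in arbitrary scattering media

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in dimension $n\ge3$ an isotropic source in the stationary radiative transport equation is determined, with Lipschitz stability, by the outgoing radiation. This holds for every bounded attenuation and every bounded scattering operator. Earlier results for anisotropic scattering required small or generic coefficients. The theorem holds on convex Euclidean domains and on Riemannian manifolds with a strictly convex function, and it has a local version. We also obtain a Neumann series that converges for arbitrarily strong scattering, and an exact controllability theorem. The proof rests on a Carleman estimate modulo functions of position, obtained by reversing time on one part of each ray.

## 1. Introduction

Let $M$ be a compact connected smooth Riemannian $n$-manifold with strictly convex boundary. The main example is a Euclidean ball; other metrics model a variable refractive index. Let $X$ be the geodesic vector field on the unit sphere bundle $SM$, so that $X=v\cdot\nabla_x$ in the Euclidean case. Steady radiation from a source $f=f(x)$ satisfies

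$$Xu+\sigma(x,v)u-\int_{S_xM}k(x,v,v')u(x,v')\,dv'=f(x).\tag{1.1}$$

The inverse source problem is to recover $f$ from the outgoing radiation, given $\sigma$, $k$ and zero incoming radiation. It models optical molecular imaging and emission tomography with scattering.

### Previous results

For $k=0$ the problem is the inversion of an attenuated X-ray transform. This was solved in the plane for $\sigma=\sigma(x)$ by Arbuzov–Bukhgeim–Kazantsev [2] and Novikov [14], and in $\mathbb R^n$, $n\geq3$, for $C^2$ weights by Finch [8]. Manifolds of dimension $n\ge3$ with a strictly convex function were treated by Uhlmann–Vasy [21] and, with smooth matrix weights, by Paternain–Salo–Uhlmann–Zhou [16].

With scattering, the best results I know are the following.

* **Small coefficients.** Sharafutdinov [18] proved stability on manifolds under a smallness condition. Bal and Tamasan [4] gave a Neumann series when the anisotropic part of $k$ is small.
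* **Generic coefficients.** Stefanov and Uhlmann [19] proved uniqueness and stability for an open dense set of sufficiently smooth pairs $(\sigma,k)$. Hubenthal [13] extended this to partial data.
* **Special kernels.** In dimension two, Fujiwara–Sadiq–Tamasan [10] and Bal–Monard [3] treated rotation-invariant kernels with finitely many angular harmonics. Bal and Monard point to the three-dimensional case as a problem of interest. Chung [7] has a partial data result for isotropic analytic scattering and constant attenuation.

The Fredholm argument of [19] leaves open whether there are exceptional media in which a nonzero source emits no radiation. We show that there are none when $n\ge3$.

### Results

Let $\mathcal W=\{u\in L^2(SM):Xu\in L^2(SM)\}$. A function $u\in\mathcal W$ is absolutely continuous along almost every geodesic, so it has incoming and outgoing boundary values $u_-$ and $u_+$. Put
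$$\|u\|_\partial^2=\|u_-\|_{L^2(\mu)}^2+\|u_+\|_{L^2(\mu)}^2,\qquad d\mu=|\langle v,\nu\rangle|\,dv\,dS,$$
where $\nu$ is the unit normal. Santaló's formula says that integration over $SM$ is integration along geodesics followed by integration against $\mu$. Unmarked norms are $L^2$ norms. We embed $M$ in a closed $n$-manifold $N$, and $\|f\|_{H^{-1/2}}$ is the norm of the zero extension of $f$ to $N$.

Call a bounded operator $Q$ on $L^2(SM)$ **local** if it commutes with multiplication by bounded functions of $x$. By Schur's test, (1.1) has the form $(X+Q)u=f$ with $Q$ local whenever
$$\sigma,\qquad \int|k(x,v,v')|\,dv',\qquad\int|k(x,v,v')|\,dv\tag{1.2}$$
are essentially bounded.

**Theorem 1.** *Let $n\ge3$, and suppose $M$ has a smooth function $\varphi$ with $\operatorname{Hess}\varphi>0$. There is a constant $C$, depending only on the geometry, such that for every local $Q$, every $u\in\mathcal W$ and every $f\in L^2(M)$,*
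$$\|u\|+\|f\|_{H^{-1/2}}\le Ce^{C\|Q\|^4}\big(\|(X+Q)u-f\|+\|u\|_\partial\big).$$
*In particular, the outgoing radiation determines $f$ in (1.1) for all coefficients satisfying (1.2).*

This covers every bounded convex domain in $\mathbb R^n$: extend $Q$ and $f$ by zero to a ball, and let the radiation propagate freely outside the domain. We do not assume that the forward problem is well posed. The proof applies unchanged to vector-valued $u$ and $f$, and hence to polarized and multigroup transport.

**Theorem 2 (local data).** *Let $p$ be a strictly convex boundary point of any Riemannian manifold of dimension $n\ge3$, and let $V$ be a neighbourhood of $p$. There is a neighbourhood $V'\subset V$ of $p$, independent of the local operator $Q$, with the following property. If $u,Xu\in L^2$ and $(X+Q)u=f(x)$ over $V$, and $u_\pm=0$ over $V\cap\partial M$, then $u=0$ and $f=0$ over $V'$.*

**Theorem 3 (reconstruction).** *In Theorem 1, assume also that $d\varphi\ne0$ on $M$. If $(X+Q)u=f(x)$ and $u_-=0$, then*
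$$u=\sum_{j\ge0}T^jRu_+ .$$
*Here $R$ is the time reversal operator defined in §4, and $\|T\|\le\frac12$ on $L^2(SM,e^{2\tau\varphi})$ for $\tau\ge C(1+\|Q\|^4)$.*

In Euclidean space one can take $\varphi=|x-x_0|^2$ with $x_0\notin M$.

Section 5 gives two consequences: exact control of the angular average of $u$, and recovery of the attenuation from a single illumination. Theorem 1 is false for $n=2$, by an example of Boman [6]. In §6 we show that uniqueness nevertheless holds in the plane for rotation-invariant kernels, which may have infinitely many harmonics.

### Method and credit

Our Neumann series and control theorem follow the pattern of Acosta's method [1] for recovering initial data in time-dependent transport, itself modelled on [20]. He propagates the measurements backward in time, shows that the error operator is a contraction, and deduces controllability by duality. The reversed equation amplifies, so his contraction requires weak scattering.

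Here we reverse time on each ray only from its exit point back to the point where $\varphi$ is smallest. On the rest of the ray we solve forward. Both propagations then move towards smaller $\varphi$, so both are small in the norm weighted by $e^{\tau\varphi}$. The requirement that the two solutions agree where they meet controls the unknown source.

That last step uses the parabolic scaling and Gaussian symbol computation of Uhlmann–Vasy [21] and Vasy [22]. It loses half a derivative, which we regain by velocity averaging, an idea from [11]. We prove the versions of both that we need. Paternain and Salo [15] have a different Carleman estimate for $X$, in negative curvature. Their weight is a function of angular frequency. Ours depends only on position and therefore commutes with every local $Q$.

## 2. The Carleman estimate

**Theorem 4.** *Let $N$ be closed, of dimension $n\ge3$, and let $\Sigma\subset N$ be compact. Suppose $\varphi$ is smooth, with $\operatorname{Hess}\varphi>0$ and $d\varphi\ne0$ on $\Sigma$. There are $C$ and $\tau_0$ such that*
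$$\tau^{1/4}\|e^{\tau\varphi}u\|\le C\|e^{\tau\varphi}(Xu-f)\|,\qquad\tau\ge\tau_0,\tag{2.1}$$
*whenever $u,Xu\in L^2(SN)$ and $f\in L^2(N)$ are supported over $\Sigma$.*

If $Q$ is local, then $\|e^{\tau\varphi}Qu\|\le\|Q\|\,\|e^{\tau\varphi}u\|$. So (2.1) implies
$$\tau^{1/4}\|e^{\tau\varphi}u\|\le C\|e^{\tau\varphi}((X+Q)u-f)\|,\qquad\tau\ge C(1+\|Q\|^4).\tag{2.2}$$

### 2.1. Localization

For $\chi=\chi(x)$ we have
$$X(\chi u)-\chi f=\chi(Xu-f)+(X\chi)u,$$
and $\chi f$ is again a function of $x$. After summing over a finite partition of unity, the terms $(X\chi)u$ are absorbed by the left side of (2.1) for large $\tau$. It therefore suffices to prove (2.1) in a small neighbourhood of each $x_0\in\Sigma$.

Subtract a constant from $\varphi$ and choose coordinates $x=(x',x_n)$ centred at $x_0$ with $\varphi=x_n$. Let $O$ be a closed geodesic ball about $x_0$ in this chart. Take it so small that its boundary is strictly convex, its geodesic segments are minimizing, and
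$$0<c_0\le(\varphi\circ\gamma)''\le C_0$$
for unit speed geodesics $\gamma$ in $O$. We assume that $u$ and $f$ are supported over $B_\delta=\{|x|\le\delta\}$, where $\delta$ will be fixed in §2.2.

Put $\varepsilon=\tau^{-1/2}$ and
$$U=e^{\tau\varphi}u,\qquad F=e^{\tau\varphi}f,\qquad G=e^{\tau\varphi}(Xu-f),$$
so that
$$XU-\tau(X\varphi)U=F+G.\tag{2.3}$$
With $D=-i\partial_x$ and $\langle\zeta\rangle=(1+|\zeta|^2)^{1/2}$, define
$$[F]_\varepsilon=\|\langle\varepsilon D\rangle^{-1/2}F\|_{L^2(\mathbb R^n)}.$$

We will use the elementary bound
$$\int_{S^{n-1}}\langle w\cdot\zeta\rangle^{-2}\,dw\le C\langle\zeta\rangle^{-1},\tag{2.4}$$
valid for $n\ge2$, and the following lemma.

**Lemma 5.** *Let $A$ be a real diagonal matrix with $\|A\|\le\delta$. Suppose that*
$$\delta^{|k|}|\partial_x^kp(x,\zeta)|\le\Lambda\langle\zeta\rangle^{-1}\qquad\text{for }|x|\le2\delta,\ |k|\le n+1.$$
*Then, for $F\in L^2$ supported in $B_\delta$,*
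$$|(p(x,AD)F,F)|\le C_n\Lambda\|\langle AD\rangle^{-1/2}F\|^2.$$

*Proof.* Multiply $p$ by a cutoff $\chi(x/\delta)$ that equals $1$ on $B_\delta$ and is supported in $B_{2\delta}$. This does not change the form. The Fourier transform of $p$ in $x$ then satisfies
$$|\hat p(\eta,\zeta)|\le C\Lambda\delta^n\langle\delta\eta\rangle^{-n-1}\langle\zeta\rangle^{-1}.$$
The form is a constant multiple of
$$\iint\hat p(\eta,A\zeta)\hat F(\zeta)\overline{\hat F(\zeta+\eta)}\,d\zeta\,d\eta .$$
Use $\langle A\zeta\rangle^{-1/2}\le C\langle\delta\eta\rangle^{1/2}\langle A(\zeta+\eta)\rangle^{-1/2}$, apply Cauchy–Schwarz in $\zeta$, and integrate in $\eta$. ∎

### 2.2. The matching condition controls the source

**Proposition 6.** *If $\delta$ is small enough and $\varepsilon\le\delta$, then $[F]_\varepsilon\le C\varepsilon^{-1/2}\|G\|$.*

*Proof.* For a maximal geodesic $\gamma$ in $O$, let $m=m(\gamma)$ be the minimum of $\varphi$ on $\gamma$, attained at time $t_*$. By convexity,
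$$\varphi(\gamma(t))-m\ge\tfrac{c_0}2(t-t_*)^2.\tag{2.5}$$
Define
$$JF(\gamma)=\int_\gamma e^{-\tau(\varphi-m)}F\,dt .$$
Since $\int_\gamma Xu\,dt=0$ for almost every $\gamma$, we have $JF=-JG$. By (2.5), Cauchy–Schwarz and Santaló's formula,
$$\int|JF|^2\,d\mu\le C\varepsilon\|G\|^2 .$$
It remains to prove, for every $F\in L^2$ supported in $B_\delta$, that
$$\int|JF|^2\,d\mu\ge c\,\varepsilon^2[F]_\varepsilon^2.\tag{2.6}$$
By density we may take $F$ smooth. The cutoffs and constants in Steps 1–4 do not depend on $\delta$.

*Step 1: coordinates on nearly tangent rays.* Write $\gamma_{x,v}(t)=x+t\,\Theta(x,v,t)$, where $\Theta=(\Theta',\Theta_n)$ is smooth and $\Theta(x,v,0)=v$. Set
$$r=t|\Theta'|,\qquad\omega=\Theta'/|\Theta'|,\qquad\beta=\Theta_n/|\Theta'|,$$
so that $\gamma_{x,v}(t)=x+r(\omega,\beta)$.

At $t=0$ we have $\partial_tr>0$, and $v\mapsto(\omega,\beta)$ is a diffeomorphism from $\{v\in S_xN:v'\ne0\}$ onto $S^{n-2}\times\mathbb R$. Hence there are $t_0,b_0,\delta_0>0$ such that, for $|x|\le\delta_0$, the map $(t,v)\mapsto(r,\omega,\beta)$ is a diffeomorphism from $\{|t|<t_0,\ |v_n|<b_0\}$ onto its image. It depends smoothly on $x$.

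Choose $\kappa\in C_c^\infty((-d,d);[0,1])$ with $\kappa(0)=1$. If $|x|\le\delta_0$ and $|m(\gamma_{x,v})|<d$, then (2.5) gives $c_0t_*^2/2\le\delta_0+d$. We take $\delta_0$ and $d$ small. The minimum is then interior and nondegenerate, so $m$ is smooth in $(x,v)$ there. Moreover $|v_n|\le C_0|t_*|<b_0/2$.

By Santaló's formula,
$$\int\kappa(m)|JF|^2d\mu=\int\overline{F(x)}\int_{S_xN}\int\kappa(m)e^{-\tau q}F(\gamma_{x,v}(t))\,dt\,dv\,d\mathrm{vol}(x),$$
where
$$q=\varphi(x)+\varphi(\gamma_{x,v}(t))-2m.$$
Only $|t|\le C\delta$ contributes. For small $\delta$ we may therefore insert a fixed cutoff in $t$, supported in $|t|<t_0$ and equal to $1$ near $0$. After changing variables, the right side becomes
$$\int\overline{F(x)}\iiint a(x,r,\omega,\beta)\,e^{-\tau q}\,F(x+r(\omega,\beta))\,dr\,d\beta\,d\omega\,dx.\tag{2.7}$$
Here $a$ is smooth, compactly supported in $(r,\beta)$, and $a(0,0,\omega,0)>0$.

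*Step 2: the exponent.* By (2.5), $q\ge c(t^2+t_*^2)$. Also $|r|\le C|t|$ and $|\beta|\le C(|v_n|+|t|)\le C(|t_*|+|t|)$. Thus, near the support of $a$,
$$q\ge c(r^2+\beta^2).\tag{2.8}$$

Let $\alpha(x,\omega)=\frac12\operatorname{Hess}_x\varphi((\omega,0),(\omega,0))>0$. Use the affine parameter $s=t|v'|$, for which the initial velocity is $(\omega_0,b)=v/|v'|$. Write $O_j$ for $O((|s|+|b|)^j)$. Then
$$\varphi(\gamma)=\varphi(x)+bs+\alpha(x,\omega_0)s^2+O_3 .$$
It follows that
$$r=s+O_2,\qquad\omega=\omega_0+O_1,\qquad\beta=b+\alpha r+O_2,\qquad\varphi(x)-m=\frac{b^2}{4\alpha}+O_3 .$$
Since $q=2(\varphi(x)-m)+r\beta$, we obtain
$$q=q_0+O(|r|^3+|\beta|^3),\qquad q_0=\frac{\alpha r^2}2+\frac{\beta^2}{2\alpha}.\tag{2.9}$$
Patch $q$ with $q_0$ outside the support of $a$. Then $q$ is smooth for all $(r,\beta)$, satisfies (2.8) and (2.9), and equals $q_0$ for large $(r,\beta)$.

*Step 3: rescaling.* Replace $(r,\beta)$ by $(\varepsilon r,\varepsilon\beta)$, and let $A=\operatorname{diag}(\varepsilon,\dots,\varepsilon,\varepsilon^2)$. Then (2.7) equals $\varepsilon^2(p_\varepsilon(x,AD)F,F)$, where
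$$p_\varepsilon(x,\zeta)=\iiint a_\varepsilon\,e^{ir(\omega\cdot\zeta'+\beta\zeta_n)}\,dr\,d\beta\,d\omega,\qquad a_\varepsilon=\big(ae^{-q/\varepsilon^2}\big)(x,\varepsilon r,\omega,\varepsilon\beta).$$
By Taylor's formula, $\varepsilon^{-2}q(x,\varepsilon r,\omega,\varepsilon\beta)$ is smooth down to $\varepsilon=0$, where it equals $q_0$. Its derivatives grow at most polynomially in $(r,\beta)$. By (2.8), every derivative of $a_\varepsilon$ in $(\varepsilon,x)$ is therefore a Schwartz function of $(r,\beta)$, uniformly in $\varepsilon\in[0,1]$, $x$ and $\omega$. Integrating first in $r$ gives
$$|\partial_\varepsilon^j\partial_x^kp_\varepsilon(x,\zeta)|\le C_{jk}\iint\langle\omega\cdot\zeta'+\beta\zeta_n\rangle^{-2}\langle\beta\rangle^{-n}\,d\beta\,d\omega\le C_{jk}'\langle\zeta\rangle^{-1}.\tag{2.10}$$
The last inequality follows from (2.4) with $w=(\omega,\beta)/\langle\beta\rangle$, for which $dw=\langle\beta\rangle^{-n}d\beta\,d\omega$.

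*Step 4: the model symbol.* At $\varepsilon=0$ and $x=0$, the integrals in $\beta$ and $r$ are Gaussian. They give
$$p_0(0,\zeta)=\frac{2\pi}{\langle\zeta_n\rangle}\int_{S^{n-2}}a(0,0,\omega,0)\exp\Big(-\frac{(\omega\cdot\zeta')^2}{2\alpha(0,\omega)\langle\zeta_n\rangle^2}\Big)\,d\omega .$$
Because $n\ge3$, the set $\{\omega\in S^{n-2}:|\omega\cdot\zeta'|\le\langle\zeta_n\rangle\}$ has measure at least $c\langle\zeta_n\rangle/\langle\zeta\rangle$. This is the only use of the assumption on the dimension. Hence
$$p_0(0,\zeta)\ge c_1\langle\zeta\rangle^{-1}.$$

*Step 5: freezing coefficients.* Let $\varepsilon\le\delta\le\delta_0/2$. By (2.10), Lemma 5 applies to $p_\varepsilon(x,\zeta)-p_0(0,\zeta)$ with $\Lambda=C\delta$. Therefore
$$\int|JF|^2d\mu\ge\int\kappa(m)|JF|^2d\mu\ge\varepsilon^2(c_1-C\delta)\|\langle AD\rangle^{-1/2}F\|^2 .$$
Fix $\delta$ with $C\delta\le c_1/2$. Since $\langle A\zeta\rangle\le\langle\varepsilon\zeta\rangle$, (2.6) follows. ∎

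### 2.3. Velocity averaging

The geodesic flow preserves the measure on $SN$, so $X$ is skew-adjoint on $L^2(SN)$. Regard $F$ as a function on $SN$.

**Proposition 7.** *For small $\varepsilon$, the function $W=(X+\varepsilon^{-1})^{-1}F$ satisfies $\|W\|\le C\varepsilon[F]_\varepsilon$.*

*Proof.* Let $S(\lambda)=\|\mathbf 1_{[-\lambda,\lambda]}(iX)F\|^2$. Choose an even $\psi\in C_c^\infty(\mathbb R)$ with $\hat\psi\ge\mathbf 1_{[-1,1]}$. By the spectral theorem,
$$S(\lambda)\le\int\lambda\psi(\lambda t)(e^{tX}F,F)\,dt=\int\overline{F(x)}\int_{S_xN}\int\lambda\psi(\lambda t)F(\gamma_{x,v}(t))\,dt\,dv\,d\mathrm{vol}(x).$$
For large $\lambda$ only small $t$ occurs. We may then use $r=t|\Theta|$ and $w=\Theta/|\Theta|\in S^{n-1}$ as variables. In these variables $\gamma_{x,v}(t)=x+rw$ and $t=r\,e(x,r,w)$, with $e$ smooth and positive.

After replacing $r$ by $r/\lambda$, the right side becomes $(p(x,D/\lambda)F,F)$, where
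$$p(x,\zeta)=\iint\psi\big(r\,e(x,r/\lambda,w)\big)\,j(x,r/\lambda,w)\,e^{irw\cdot\zeta}\,dr\,dw$$
and $j$ is a smooth Jacobian. The amplitude is supported in a fixed interval of $r$, and its derivatives are bounded uniformly in $\lambda$. By (2.4), $|\partial_x^kp|\le C_k\langle\zeta\rangle^{-1}$. For $\lambda\ge1/\varepsilon$, Lemma 5 gives
$$S(\lambda)\le C\|\langle D/\lambda\rangle^{-1/2}F\|^2\le C\lambda\varepsilon[F]_\varepsilon^2 .$$
A dyadic decomposition of the spectrum now yields
$$\|W\|^2\le\varepsilon^2\sum_{l\ge0}4^{1-l}S(2^l/\varepsilon)\le C\varepsilon^2[F]_\varepsilon^2 .\qquad∎$$

### 2.4. Time reversal on one ray

**Lemma 8.** *Let $\phi$ satisfy $c_0\le\phi''\le C_0$ on $[0,\ell]$. Suppose $U,V\in H_0^1(0,\ell)$ and $U'-\tau\phi'U=V'+H$. Then*
$$\|U\|\le C(\|V\|+\tau^{-1/2}\|H\|),$$
*where $C$ depends only on $c_0$ and $C_0$.*

*Proof.* The function $Y=U-V$ vanishes at both ends and solves $Y'-\tau\phi'Y=\tau\phi'V+H$. Let $t_*$ be the minimum point of $\phi$. For $t>t_*$ we solve backward from $\ell$:
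$$Y(t)=-\int_t^\ell e^{-\tau(\phi(s)-\phi(t))}\big(\tau\phi'(s)V(s)+H(s)\big)\,ds .$$
For $t_*<t<s$ we have $\phi'(t)\ge0$ and
$$\phi(s)-\phi(t)\ge\phi'(t)(s-t)+\frac{c_0}2(s-t)^2\ge\frac{c_0}{2C_0}\phi'(s)(s-t).$$
So the kernel acting on $H$ is at most $e^{-c_0\tau(s-t)^2/2}$, and its operator norm is at most $C\tau^{-1/2}$. The kernel acting on $V$ has integral at most $1$ in $s$ and at most $2C_0/c_0$ in $t$. By Schur's test it is bounded uniformly in $\tau$.

For $t<t_*$ we solve forward from $0$ and argue in the same way. ∎

*Proof of Theorem 4.* Take $\chi(x)$ supported in the interior of $O$ and equal to $1$ on $B_\delta$. Then
$$F=\chi(X+\varepsilon^{-1})W=X(\chi W)+(\varepsilon^{-1}\chi-X\chi)W .$$
By (2.3), Lemma 8 applies on almost every maximal geodesic of $O$, with
$$V=\chi W,\qquad H=G+(\varepsilon^{-1}\chi-X\chi)W.$$
Square the estimate and integrate over geodesics. Propositions 7 and 6 then give
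$$\|U\|\le C(\|W\|+\varepsilon\|G\|)\le C\varepsilon([F]_\varepsilon+\|G\|)\le C\varepsilon^{1/2}\|G\| .$$
This is (2.1). ∎

## 3. Proofs of Theorems 1 and 2

Near any point there is a strictly convex function without critical points, for example $x_1+|x|^2$ in normal coordinates. We call such a function a *local weight*.

*Proof of Theorem 1.* Let $L=\|Q\|$ and $\mathcal D=\|(X+Q)u-f\|+\|u\|_\partial$. We may assume $\mathcal D<\infty$. Extend $\varphi$ as a strictly convex function to a thin compact neighbourhood $M_1$ of $M$ in $N$. Extend $Q$ and $f$ by zero.

By strict convexity of $\partial M$, there is $t_1>0$ such that every geodesic leaving $M$ stays in $M_1\setminus M$ for times in $(0,2t_1]$. Fix a smooth $\chi$ with $\chi(0)=1$ and $\chi(t)=0$ for $t\ge t_1$. Extend $u$ by $\chi(t)u_+$ at time $t\le t_1$ after exit, by $\chi(t)u_-$ at time $t\le t_1$ before entry, and by zero elsewhere.

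The extension is absolutely continuous along almost every geodesic and is supported over $M_1$. By Santaló's formula, $g=(X+Q)u-f$ satisfies $\|g\|_{L^2(SN)}\le C\mathcal D$. We claim that
$$\|u\|\le Ce^{CL^4}\|g\|.\tag{3.1}$$
If $\varphi$ has no critical point in $M$, we may assume it has none in $M_1$. Then (3.1) is (2.2) with $\tau=C(1+L^4)$.

Otherwise let $x_*\in M$ be a critical point. Since $\partial M$ is convex, any two points of $M$ are joined by a geodesic in $M$. So $x_*$ is the strict global minimum of $\varphi$ and its only critical point. This remains true on $M_1$ if $M_1$ is thin enough. Normalize $\varphi(x_*)=0$, and choose $a>0$ so small that a local weight is defined near $M_1\cap\{\varphi\le4a\}$.

Apply (2.2) with that local weight to $\chi_1u$ and $\chi_1f$, where $\chi_1=1$ for $\varphi\le3a$ and $\chi_1=0$ for $\varphi\ge4a$. This gives
$$\|u\|_{\{\varphi\le3a\}}\le C_L\big(\|g\|+\|u\|_{\{\varphi\ge3a\}}\big),\qquad C_L=Ce^{CL^4}.$$
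Next apply (2.2) with the weight $\varphi$ to $\chi_2u$ and $\chi_2f$, where $\chi_2=0$ for $\varphi\le a$ and $\chi_2=1$ for $\varphi\ge2a$. This gives
$$\|u\|_{\{\varphi\ge3a\}}\le Ce^{C\tau}\|g\|+Ce^{-a\tau}\|u\|_{\{\varphi\le2a\}} .$$
Take $\tau=C'(1+L^4)$, with $C'$ so large that $CC_Le^{-a\tau}\le\frac12$. The two inequalities together give (3.1).

It remains to estimate $f$. Cover $M$ by finitely many neighbourhoods in which Proposition 6 holds for a local weight, and let $\{\eta_j\}$ be a subordinate partition of unity. With $\tau$ fixed independently of $L$, that proposition gives
$$\|\eta_jf\|_{H^{-1/2}}\le C\|X(\eta_ju)-\eta_jf\|\le C\big(\|g\|+(1+L)\|u\|\big).$$
Sum over $j$ and use (3.1). ∎

*Proof of Theorem 2.* Extend the manifold across the boundary near $p$. Let $\rho$ be a boundary defining function, positive inside $M$. Its Hessian is negative definite on $T_p\partial M$. Put
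$$\varphi=-\rho+C_1\rho^2-c_2\operatorname{dist}(\cdot,p)^2,$$
choosing first $C_1$ large and then $c_2>0$ small. On a small closed ball $\Sigma$ about $p$, with $\Sigma\cap M\subset V$, we have $\operatorname{Hess}\varphi>0$ and $d\varphi\ne0$. We also have $\varphi\le-c_2\operatorname{dist}(\cdot,p)^2$ on $\Sigma\cap M$. So for small $a>0$, the set $\Sigma\cap M\cap\{\varphi\ge-3a\}$ does not meet $\partial\Sigma$.

Extend $u$, $f$ and $Q$ by zero outside $M$. The equation still holds over $\Sigma$, because $u_\pm=0$. Let $\chi=1$ for $\varphi\ge-2a$ and $\chi=0$ for $\varphi\le-3a$. Apply (2.2) to $\chi u$ and $\chi f$, taken to be zero outside $\Sigma$. We get
$$e^{-a\tau}\|u\|_{\Sigma\cap\{\varphi>-a\}}\le Ce^{-2a\tau}\|u\|_\Sigma .$$
Letting $\tau\to\infty$ shows that $u=0$, and hence $f=0$, over $V'=\Sigma\cap M\cap\{\varphi>-a\}$. ∎

**Remark.** Taking $Q=X\log w$ in Theorem 1 gives injectivity of the X-ray transform with any measurable weight $w>0$ for which $\log w$ and $X\log w$ are bounded. No regularity across rays is needed. By contrast, Goncharov and Novikov [12] showed that Hölder continuity of $w$ with a small exponent does not imply injectivity.

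## 4. The Neumann series

Let $\mathcal H=L^2(SM,e^{2\tau\varphi})$, with norm $\|\cdot\|_\tau$. Geodesics in $M$ have bounded length, because $\varphi$ is strictly convex. On a maximal geodesic $\gamma:[0,\ell]\to M$, define
$$\vartheta(t)=\frac{\int_0^te^{-2\tau\varphi(\gamma(s))}ds}{\int_0^\ell e^{-2\tau\varphi(\gamma(s))}ds}.$$
This function rises from $0$ to $1$ near the minimum of $\varphi\circ\gamma$.

Given a right side $g$ and an outgoing value $h$, we blend the forward solution of $Xu=g$ with the time-reversed one:
$$(1-\vartheta)\int_0^tg+\vartheta\Big(h-\int_t^\ell g\Big)=\vartheta h+Eg,\qquad Eg:=\int_0^tg-\vartheta\int_0^\ell g .$$
Put $\Pi g=\vartheta'\int_0^\ell g$. On each geodesic this is the orthogonal projection onto $e^{-2\tau\varphi}$ in the weighted norm, so $\Pi$ is an orthogonal projection on $\mathcal H$.

The function $Eg$ vanishes at both ends of each geodesic, and $XEg=g-\Pi g$. Apply Theorem 4 with $\Sigma=M$ to the pairs $(Eg,0)$ and $(Ef,f)$, where $g\in\mathcal H$ and $f\in L^2(M)$. We obtain
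$$\|Eg\|_\tau\le C\tau^{-1/4}\|g\|_\tau,\qquad\|Ef\|_\tau\le C\tau^{-1/4}\|\Pi f\|_\tau .$$
By the second bound, $B(\Pi f)=Ef$ defines an operator on $\Pi L^2(M)$. Extend it by continuity to the closure, and by zero on the orthogonal complement. Then $\|B\|\le C\tau^{-1/4}$. The operator $B$ is a weighted least squares inversion of the unattenuated X-ray transform, followed by $E$. It does not depend on $Q$.

Define
$$Rh=\vartheta h+B(\vartheta'h),\qquad T=(B\Pi-E)Q .$$

*Proof of Theorem 3.* We have $\|T\|\le2C\tau^{-1/4}\|Q\|$, which is at most $\frac12$ in the stated range of $\tau$. Let $h=u_+$. Since $Xu=f-Qu$ and $u_-=0$,
$$u=\vartheta h+E(f-Qu),\qquad\Pi f=\vartheta'h+\Pi Qu .$$
Substituting $Ef=B\Pi f$ gives $u=Rh+Tu$, and the series follows. ∎

The source is then $f=(X+Q)u$. The use of a Carleman weight to make a reconstruction iteration contract appears, for waves, in [5].

## 5. Two consequences

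We keep the hypotheses of Theorem 1. As in [1], duality turns stability into controllability.

**Corollary 9 (exact control of the angular average).** *For every local $Q$ and every $\rho\in H^{1/2}(M)$, there is $w\in\mathcal W$ with*
$$(X+Q)w=0,\qquad\int_{S_xM}w\,dv=\rho(x),\qquad\|w\|+\|w\|_\partial\le Ce^{C\|Q\|^4}\|\rho\|_{H^{1/2}} .$$

The control is the steady illumination $w_-$, which need not be nonnegative.

*Proof.* The operator $-Q^*$ is local. By Theorem 1, for $u\in C^\infty(SM)$ and $f\in L^2(M)$, the number $(f,\rho)$ is a bounded linear functional of the triple $(f-(X-Q^*)u,\,u_+,\,u_-)$. By the Riesz theorem there are $w\in L^2(SM)$ and $b_\pm\in L^2(\mu)$, with norms at most $Ce^{C\|Q\|^4}\|\rho\|_{H^{1/2}}$, such that
$$(f,\rho)=(f-(X-Q^*)u,\,w)+(u_+,b_+)-(u_-,b_-).$$
Taking $u=0$ gives $\int w\,dv=\rho$. Taking $f=0$ and $u$ supported in the interior gives $(X+Q)w=0$. Finally take $f=0$ and $u$ vanishing near the vectors tangent to $\partial M$. Integration by parts along geodesics gives $w_\pm=b_\pm$. ∎

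**Corollary 10 (one illumination determines the attenuation).** *Let $K$ be the integral operator of a kernel $k\ge0$ satisfying (1.2), and let $\sigma_1,\sigma_2\in L^\infty(M)$ be real. Let $u_1,u_2\in\mathcal W$ be bounded nonnegative solutions of $Xu_j+\sigma_ju_j=Ku_j$ with the same incoming value $b\ge c>0$. Then*
$$\|\sigma_1-\sigma_2\|_{H^{-1/2}}\le C\|(u_1-u_2)_+\|_{L^2(\mu)} .$$
*The constant depends on the geometry, on $c$, and on bounds for $k$, $\sigma_j$ and $u_2$.*

*Proof.* Since $Xu_2+\sigma_2u_2\ge0$, the function $u_2$ is bounded below by a positive constant. The quotient $w=(u_1-u_2)/u_2$ satisfies $w_-=0$ and
$$Xw+\Big(\sigma_1-\sigma_2+\frac{Ku_2}{u_2}\Big)w-\frac{K(u_2w)}{u_2}=\sigma_2-\sigma_1 .$$
The terms following $Xw$ form a bounded local operator applied to $w$. Theorem 1 gives the estimate. ∎

## 6. Dimension two

Boman [6] constructed a smooth positive weight $w$ in the plane and a nonzero $f\in C_c^\infty$ whose weighted line integrals all vanish. With $\sigma=X\log w$ and $k=0$, this source emits no radiation. So the hypothesis $n\ge3$ is necessary in Theorems 1 and 4.

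Uniqueness does hold for the usual physical kernels. Write $v=(\cos\theta,\sin\theta)$ and $u=\sum_ju_j(x)e^{ij\theta}$. A kernel $k(x,\theta-\theta')$ acts by $Ku=\sum_jk_j(x)u_j(x)e^{ij\theta}$.

**Theorem 11.** *Let $\Omega\subset\mathbb R^2$ be a bounded convex domain, let $\sigma\in L^\infty(\Omega)$ be real, and let $k_j\in L^\infty(\Omega)$ satisfy $\|k_j\|_\infty\to0$ as $|j|\to\infty$. If $u\in\mathcal W$, $Xu+\sigma u-Ku=f(x)$ and $u_\pm=0$, then $u=0$ and $f=0$.*

This includes every continuous kernel $k(x,\theta-\theta')$ on $\overline\Omega\times S^1$. It also includes every Henyey–Greenstein kernel $k_j=\sigma_s(x)g(x)^{|j|}$ with $\sigma_s$ bounded and $\sup|g|<1$. It removes the finiteness and smallness assumptions of [4, 10]. Romanov [17] has a stability estimate in a disc. I know that paper only from its abstract and have not compared its hypotheses with these.

*Proof.* Let $P_m$ be the projection onto the modes $j\ge m$. We first show that
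$$\|P_mu\|\le C\|P_{m+1}(X+\sigma)u\|\tag{6.1}$$
whenever $u,Xu\in L^2$ are supported over a fixed disc. The constant depends only on the disc and on $\|\sigma\|_\infty$.

*The case $\sigma=0$.* After multiplying by $e^{-im\theta}$ and mollifying in $x$, we may assume that $m=0$ and that $u$ is smooth in $x$. Put $w=P_0u$ and $G=P_1Xu$. Since $X=e^{i\theta}\partial+e^{-i\theta}\bar\partial$, we have
$$Xw=G+f_0(x)+e^{-i\theta}f_1(x),\qquad f_0=\bar\partial u_1,\quad f_1=\bar\partial u_0 .$$
The Fourier transform of $Xw$ in $x$ vanishes at $v=\pm\xi^\perp/|\xi|$. Hence
$$|\hat f_0(\xi)|^2+|\hat f_1(\xi)|^2=\tfrac12\sum_\pm|\hat G(\xi,\pm\xi^\perp/|\xi|)|^2 .$$
Polar coordinates, Plancherel's theorem on $v^\perp$, and Cauchy–Schwarz along lines give
$$\int\big(|\hat f_0|^2+|\hat f_1|^2\big)\frac{d\xi}{|\xi|}\le C\|G\|^2 .$$
A function $y$ supported in a fixed interval satisfies $\|y\|\le C\|y'\|_{H^{-1}(\mathbb R)}$, as one sees by testing $y'$ against a cut-off primitive of $y$. Apply this on each line and use (2.4):
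$$\|w\|^2\le C\iint\langle v\cdot\xi\rangle^{-2}|\widehat{Xw}|^2\,d\xi\,d\theta\le C\|G\|^2 .$$

*General $\sigma$.* We use the standard one-sided integrating factor (see [9]). First let $\sigma$ be smooth and compactly supported. The function
$$a(x,v)=\tfrac12\int\operatorname{sgn}(t)\,\sigma(x-tv)\,dt$$
is real and odd in $v$. It satisfies $Xa=\sigma$ and $|a|\le C\|\sigma\|_\infty$. Also $a_{-1}=\sigma*(2\pi\bar z)^{-1}$, so $2\partial a_{-1}=\sigma$. Comparing Fourier modes, we see that $b=2\sum_{j<0}a_je^{ij\theta}$ satisfies $Xb=\sigma$ and $\operatorname{Re}b=a$.

The functions $e^{\pm b}$ are bounded by $e^{C\|\sigma\|_\infty}$ and have no positive modes. Thus $P_me^{\pm b}=P_me^{\pm b}P_m$ for every $m$, and the first case gives
$$\|P_mu\|\le C\|P_m(e^bu)\|\le C\|P_{m+1}(e^b(X+\sigma)u)\|\le C\|P_{m+1}(X+\sigma)u\| .$$
For $\sigma\in L^\infty$, approximate $\sigma$ boundedly and almost everywhere by smooth functions. This proves (6.1).

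*Conclusion.* Extend the solution $u$ by zero, and put $\kappa_m=\sup_{j\ge m}\|k_j\|_\infty$. For $m\ge0$ we have $P_{m+1}f=0$, so (6.1) gives
$$\|P_mu\|\le C\kappa_{m+1}\|P_{m+1}u\|.$$
Iterating,
$$\|P_0u\|\le\|u\|\prod_{j=1}^m(C\kappa_j)\longrightarrow0\qquad(m\to\infty).$$
The same argument applies to $\bar u$. Hence $u=0$, and so $f=0$. ∎
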